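\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gtop}{g^{\mathrm{top}}}
\newcommand{\gsm}{g^{\mathrm{sm}}}
\newcommand{\gsing}{g^{\mathrm{sing}}}
\DeclareMathOperator{\Int}{int}

\title{A note on the topological genus of multiples of a homology class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gabai proved that the Thurston norm of a 3-manifold is half of the Gromov norm. We show that his theorem holds asymptotically for locally flat surfaces in 4-manifolds: if $\alpha$ is a class of square zero in an oriented topological 4-manifold, then the minimal genus of a locally flat surface representing $n\alpha$ is $\frac n4\|\alpha\|_1+o(n)$. The fundamental group is arbitrary, and the 4-manifold is not stabilized. The proof builds on the discovery of Feller, Miller and Pinz\'on-Caicedo that the topological cost of cabling a knot does not grow with the winding number. The smooth analogue is false: in a product of two genus two surfaces there is a class whose $n$th multiple has smooth genus $4n+1$ and topological genus $2n+o(n)$.
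\end{abstract}
\maketitle

\section{Introduction}

In a closed oriented 3-manifold, homotopy theory decides how simple an embedded surface in a given homology class can be. For a closed oriented surface $S$, let $\chi_-(S)$ be the sum of $-\chi$ over the components that are not spheres, and let $\|\alpha\|_1$ be the Gromov norm of a second homology class $\alpha$; see Section~\ref{sec:def}. By theorems of Thurston~\cite{Thu} and Gabai~\cite{Gab}, for every $n\geq 1$,
\[\min\{\chi_-(S) : S \text{ is embedded and represents } n\alpha\}=\tfrac n2\|\alpha\|_1.\]

Now let $X$ be a connected oriented 4-manifold and let $\alpha\in H_2(X;\Z)$. Write $\gtop(\alpha)$ for the least genus of a closed connected oriented locally flat surface in $X$ representing $\alpha$. Define $\gsing(\alpha)$ in the same way using continuous maps of surfaces and, when $X$ is smooth, $\gsm(\alpha)$ using smooth embeddings. Then
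\begin{equation}\label{eq:chain}
\tfrac14\|\alpha\|_1\leq\gsing(\alpha)\leq\gtop(\alpha)\leq\gsm(\alpha).
\end{equation}
Computing the last two numbers is the \emph{minimal genus problem}; see~\cite{DL} for a survey. If $X$ is closed and $\alpha\cdot\alpha\neq0$, they admit no linear bound on the multiples of $\alpha$ (Remark~\ref{rem:square}). If $\alpha\cdot\alpha=0$, parallel copies give such a bound, and the growth rate is the 4-dimensional counterpart of the Thurston norm. In the smooth category it need not agree with the Gromov norm, because on a closed symplectic manifold with $b^+>1$ and canonical class $K$ the adjunction inequality~\cite{KM,Tau} gives
\begin{equation}\label{eq:smooth}
\lim_{n\to\infty}\frac{\gsm(n\alpha)}{n}\geq\frac{|K\cdot\alpha|}{2}.
\end{equation}

Much less is known about locally flat surfaces. If $X$ is closed and simply connected, then every class of square zero is represented by a torus, by work of Lee and Wilczy\'nski~\cite{LW}. The embedding theorem of Kasprowski, Powell, Ray and Teichner~\cite{KPRT} allows other fundamental groups, provided they are good in the sense of Freedman and Quinn. It also needs a dual sphere, which a proper multiple of a class never has. Moreover, the standard list of good groups~\cite[Chapter~19]{DET} consists of amenable groups, for which the Gromov norm vanishes. Lower bounds for $\gtop$ are studied in~\cite{Cha}, and $\gsing$ is studied in~\cite{KP}. To our knowledge, it has remained open what the growth rate of $\gtop(n\alpha)$ is in general, and in particular whether Gabai's theorem survives in dimension four for locally flat surfaces.

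\subsection*{Main result: the locally flat Thurston norm is half of the Gromov norm}
We determine the growth rate in every oriented 4-manifold, compact or not.

\begin{thm}\label{thm:main}
Let $X$ be a connected oriented topological 4-manifold and let $\alpha\in H_2(X;\Z)$ satisfy $\alpha\cdot\alpha=0$. Then
\[\lim_{n\to\infty}\frac{\gtop(n\alpha)}{n}=\frac{\|\alpha\|_1}{4}.\]
\end{thm}

Any surface $S$ representing $n\alpha$ satisfies $2\chi_-(S)\geq n\|\alpha\|_1$. So the theorem also says that the least value of $\chi_-$ on locally flat representatives of $n\alpha$, connected or not, is $\frac n2\|\alpha\|_1+o(n)$. We deduce it from the inequality
\begin{equation}\label{eq:intro}
\gtop(n\alpha)\leq n\,\gsing(\alpha)+C,
\end{equation}
in which $C$ does not depend on $n$; see Proposition~\ref{prop:main}. In particular, all multiples of a spherical class of square zero are represented by locally flat surfaces of bounded genus.

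\begin{example}[A product of surfaces]\label{ex:product}
Let $S$ be a closed surface of genus two and let $\iota$ be an orientation preserving involution of $S$ with two fixed points. Let $\alpha\in H_2(S\times S)$ be the sum of the classes of the diagonal and the graph of $\iota$. In Section~\ref{sec:smooth} we show that
\[\gsm(n\alpha)=4n+1\qquad\text{and}\qquad\gtop(n\alpha)=2n+o(n).\]
\end{example}

For $\alpha$ of square zero, denote the limit in Theorem~\ref{thm:main} by $\ell(\alpha)$. It inherits the properties of the Gromov norm.

\begin{cor}\label{cor:properties}
The growth rate $\ell$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item It depends only on the image of $\alpha$ in $H_2(\pi_1(X);\R)$, and it vanishes if $\pi_1(X)$ is amenable or free.
\item If $\alpha\cdot\alpha=\alpha\cdot\beta=\beta\cdot\beta=0$, then $\ell(\alpha+\beta)\leq\ell(\alpha)+\ell(\beta)$.
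\item If $p^!\alpha$ is the transfer of $\alpha$ to a connected $d$-fold cover, then $\ell(p^!\alpha)=d\,\ell(\alpha)$.
\item Every nonnegative rational number is a value of $\ell$ on some closed 4-manifold.
\end{enumerate}
\end{cor}

\begin{proof}
Item (i) follows from Gromov's mapping and vanishing theorems~\cite{Gro}, and (ii) is the triangle inequality. For (iii), lifting cycles gives $\|p^!\alpha\|_1\leq d\|\alpha\|_1$, and $p_*p^!\alpha=d\alpha$ gives the reverse inequality. For (iv), every nonnegative rational is the Gromov norm of an integral second homology class of a finitely presented group~\cite[Theorem~D]{HL}. Lift that class to a closed 4-manifold with this fundamental group, and make its square zero by adding the generators of some summands $\pm\C P^2$.
\end{proof}

Theorem~\ref{thm:main} is asymptotic and does not compute the genus of any single class. Our method leaves the following open, even for Example~\ref{ex:product}.

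\begin{prob}
If $\alpha\cdot\alpha=0$, is $\gtop(n\alpha)-\gsing(n\alpha)$ bounded independently of $n$?
\end{prob}

\subsection*{Outline of Proof of Theorem~\ref{thm:main}}
To prove~\eqref{eq:intro}, we first represent $\alpha$ by an embedded surface $F$ of genus $\gsing(\alpha)+1$ in $X\#m(S^2\times S^2)$. We then cable $F$, that is, we embed an $n$-fold cyclic cover of $F$ in its normal bundle. The cable represents $n\alpha$, and the number $m$ has not changed. Finally we remove the $m$ summands, at the price of a number of tubes that does not depend on $n$. The strategy of embedding stably and then destabilizing goes back to~\cite{LW}. What is new is that the destabilization has bounded cost and works for every fundamental group.

Two further perspectives explain where these features come from.

\subsection*{The satellite perspective}
Let $g_\Z(K)$ be the least genus of a locally flat surface in $B^4$ with boundary the knot $K$ whose complement has fundamental group $\Z$. Feller, Miller and Pinz\'on-Caicedo~\cite{FMP} proved that $g_\Z(P(K))\leq g_\Z(P(U))+g_\Z(K)$ for every pattern $P$, whatever its winding number. In the $0$-trace of $K$, the $(n,1)$-cable of $K$ bounds a disk made from $n$ copies of the core of the 2-handle. Hence their theorem gives $\gtop(n\alpha)\leq g_\Z(K)$ for the generator $\alpha$, which is~\eqref{eq:intro} for this manifold.

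The reason behind their theorem is that cabling replaces a Hermitian matrix $A(t)$ by $A(t^n)$, and the genus depends on the size of the matrix rather than on its entries. McCoy~\cite{McC} expressed this in terms of null-homologous twists. Feller and Lewark~\cite{FL} showed that, for surfaces with group $\Z$ in a stabilized 4-ball, a summand $S^2\times S^2$ can be exchanged for a handle. We use the same mechanism. The matrix $(u_{ij})$ in Section~\ref{sec:trade} has entries that depend on $n$ in an uncontrolled way, but we only pay for its size.

\subsection*{The fundamental group perspective}
We never apply the disk embedding theorem to the group $\pi_1(X)$. All of the destabilization takes place in a stabilized 4-ball. The complement of the cable in this ball has a large fundamental group. However, we find two nested regions in the ball such that the algebra can be done in the smaller one, while the image of its group in the larger one is cyclic. This is all that the proof of the disk embedding theorem needs, an observation which appears in work of Cha and Powell~\cite{ChP}.

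\section{Definitions and main result for the singular genus}\label{sec:def}

All manifolds are oriented, and homology has integer coefficients unless stated otherwise. The interior of $X$ with a point removed is smoothable~\cite[Section~8.2]{FQ}. It has the same second homology as $X$, and every map of a surface to $X$ can be homotoped into it. When constructing surfaces, we therefore assume that $X$ is smooth and has no boundary.

\begin{definition}
The \emph{Gromov norm} $\|\alpha\|_1$ of $\alpha\in H_2(X)$ is the infimum of $\sum|a_i|$ over all real singular cycles $\sum a_i\sigma_i$ that represent the image of $\alpha$ in $H_2(X;\R)$.
\end{definition}

We use the standard description of this seminorm by surfaces~\cite{BG,CL}: it is the infimum of $2\chi_-(S)/k$ over all $k\geq1$ and all maps $f\colon S\to X$ of closed, possibly disconnected surfaces with $f_*[S]=k\alpha$ in $H_2(X;\R)$. This gives the first inequality in~\eqref{eq:chain}, as well as the following.

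\begin{lemma}\label{lem:gromov}
For every $\alpha\in H_2(X)$ we have $\inf_{k\geq1}\gsing(k\alpha)/k=\frac14\|\alpha\|_1$.
\end{lemma}

\begin{proof}
One inequality follows from~\eqref{eq:chain}. For the other, take $f$ and $k$ as above. After replacing spheres by tori, assume that all $c$ components of $S$ have positive genus. Let $d$ be a positive multiple of the order of the torsion class $f_*[S]-k\alpha$. The connected sum of connected $d$-fold covers of the components represents $dk\alpha$ and has genus $\frac d2\chi_-(S)+c$. Divide by $dk$ and let $d$ tend to infinity.
\end{proof}

\begin{remark}\label{rem:square}
The hypothesis $\alpha\cdot\alpha=0$ is necessary, by Rokhlin's argument~\cite{Rok}. Let $X$ be closed and $n$ even. A double cover of $X$ branched along a genus $g$ representative of $n\alpha$ has signature $2\sigma(X)-\frac12n^2\,\alpha\cdot\alpha$ and Euler characteristic $2\chi(X)+2g-2$. Its first Betti number is bounded in terms of $X$. Hence $4g\geq n^2|\alpha\cdot\alpha|-O(1)$.
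\end{remark}

\subsection*{Main result about the singular genus}

\begin{prop}\label{prop:main}
Let $X$ be a connected 4-manifold and let $\beta\in H_2(X)$ satisfy $\beta\cdot\beta=0$. There is a constant $C$ such that
\[\gtop(n\beta)\leq n\,\gsing(\beta)+C\qquad\text{for all }n\geq1.\]
\end{prop}

We first explain how this implies the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:chain}, $\gtop(n\alpha)/n\geq\frac14\|\alpha\|_1$ for all $n$. Fix $k\geq1$, put $h=\gsing(k\alpha)$, and represent $k\alpha$ by a generic immersion $f$ of a connected surface $S$ of genus $h$. Represent $\alpha$ by a connected smoothly embedded surface $T$ transverse to $f$. Since $\alpha\cdot k\alpha=0$, the points of $T\cap f(S)$ can be paired with opposite signs. Tubing $T$ along disjoint arcs in $S$ that join the pairs makes $T$ disjoint from $f(S)$. The normal bundle of $T$ is trivial, so $T$ has a neighborhood $T\times D^2$ that misses $f(S)$.

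Apply Proposition~\ref{prop:main} to the class $f_*[S]$ in $X\setminus(T\times D^2)$. For $n=qk+r$ with $q\geq1$ and $0\leq r<k$, we obtain a surface of genus at most $qh+C$ that represents $qk\alpha$ and misses $T\times D^2$. Joining it by tubes to $r$ parallel copies of $T$ shows that
\[\gtop(n\alpha)\leq qh+C+k\,g(T).\]
Thus $\limsup_n\gtop(n\alpha)/n\leq\gsing(k\alpha)/k$ for every $k$, and Lemma~\ref{lem:gromov} completes the proof.
\end{proof}

The proof of Proposition~\ref{prop:main} takes place in a stabilization of $X$, for which we fix some notation.

\begin{definition}
Let $Z$ be $\#^m(S^2\times S^2)$ with an open ball removed, let $B_0\subset X$ be a smooth 4-ball, and let $X_m=(X\setminus\Int B_0)\cup Z$. We regard $H_2(X)$ as the first summand of $H_2(X_m)=H_2(X)\oplus H_2(Z)$. A \emph{block} is a submanifold $(B\setminus\Int B_0)\cup Z$ of $X_m$, where $B\subset X$ is a smooth 4-ball containing $B_0$.
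\end{definition}

A block is simply connected and has boundary $S^3$. The next statement, which we prove in Section~\ref{sec:trade}, takes us back from $X_m$ to $X$.

\begin{prop}\label{prop:trade}
Let $\Sigma\subset X_m$ be a closed connected smooth surface representing a class $\beta\in H_2(X)$. Let $R_0,R_1\subset X_m$ be compact connected smooth 4-dimensional submanifolds, with boundaries transverse to $\Sigma$, such that
\begin{enumerate}[label=(\alph*)]
\item $Z\subset R_0\subset\Int R_1$, and $R_1$ is contained in a block;
\item the homomorphism $\pi_1(R_0)\to\pi_1(R_1)$ is trivial;
\item for $i=0,1$, the surface $\Sigma\cap R_i$ has $c_i\geq1$ components, and $\pi_1(R_i\setminus\Sigma)$ is generated by $r_i$ elements.
\end{enumerate}
Then $\beta$ is represented in $X$ by a connected locally flat surface of genus at most
\[g(\Sigma)+2m+c_0+c_1+r_0+r_1.\]
\end{prop}

We need two lemmas to apply it. The first is a version of an argument of Freedman and Kirby~\cite{FK}.

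\begin{lemma}\label{lem:stable}
Let $\beta\in H_2(X)$ and $h=\gsing(\beta)$. For some $m\geq1$, the class $\beta$ is represented by a connected smoothly embedded surface $F\subset X_m$ of genus $h+1$ which contains a nonseparating simple closed curve $\gamma$ that is null-homotopic in $X_m$.
\end{lemma}

\begin{proof}
A \emph{membrane} on a smooth surface $F$ is a smoothly embedded disk $D$ with $D\cap F=\partial D$, normal to $F$ along $\partial D$. The normal direction of $\partial D$ in $F$ is a nowhere zero section of the normal bundle of $D$ over $\partial D$. The \emph{twisting} of $D$ is the integer obstruction to extending this section without zeros.

Represent $\beta$ by a generic immersion of a connected surface of genus $h$. After adding cusps, it has $k\geq2$ double points. The boundary of a small ball about a double point meets the surface in an oriented Hopf link. Replace the two disks in the ball by an annulus that this link bounds in the boundary sphere. The core of the annulus is an unknot with framing $\pm1$, so it bounds a membrane of twisting $\pm1$ in the ball. We obtain a connected embedded surface $F$ of genus $h+k$ representing $\beta$, with disjoint membranes $D_1,\dots,D_k$ of odd twisting whose boundaries $a_1,\dots,a_k$ together do not separate $F$. We show that one stabilization of the ambient manifold reduces $k$ by one, as long as $k\geq2$. The lemma then follows with $m=k-1$, taking for $\gamma$ the last remaining curve.

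Join $a_1$ to $a_2$ by an arc in $F$ whose interior misses all $a_j$. A neighborhood of $a_1$, $a_2$ and the arc is a pair of pants. Let $c$ be its boundary component that runs along the arc. Then $c,a_2,\dots,a_k$ are disjoint and homologically independent, so together they do not separate $F$. The boundary connected sum along the arc of parallel copies of $D_1$ and $D_2$ is a membrane $D$ with boundary $c$. Its twisting is the sum of those of $D_1$ and $D_2$, hence even.

Let $c'\subset\Int D$ be a parallel copy of $c$, so close to $c$ that the collar $A\subset D$ between them misses $D_2,\dots,D_k$. Frame $c'$ using its normal direction in $D$ and the section above, transported along $A$. This framing differs by an even number of twists from the one induced by the disk $D'\subset D$ bounded by $c'$. Surgery on $c'$ therefore adds a summand $S^2\times S^2$ to a ball neighborhood of $D'$. This ball misses $F$, so $F$ still represents $\beta$. After the surgery, $A$ is capped off by a disk $D^2\times\{\mathrm{pt}\}\subset D^2\times S^2$. The result is a membrane of twisting zero with boundary $c$, disjoint from $D_2,\dots,D_k$. Compressing $F$ along it gives a homologous connected surface of genus $h+k-1$, on which $D_2,\dots,D_k$ are membranes as required.
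\end{proof}

Fix $F$ and $\gamma$ as in Lemma~\ref{lem:stable}. A \emph{$\gamma$-annulus} is an annulus in $F$ whose core is isotopic in $F$ to $\gamma$. Call a block $N$ \emph{adapted} if $\partial N$ is transverse to $F$ and $F\cap N$ is a nonempty disjoint union of disks and $\gamma$-annuli.

\begin{lemma}\label{lem:blocks}
For every adapted block $N$ there are an adapted block $N'$ and a compact connected smooth submanifold $R$ with $N\subset R\subset\Int N'$, such that $\partial R$ is transverse to $F$ and $F\cap R$ is a disjoint union of $\gamma$-annuli.
\end{lemma}

\begin{proof}
Let $\Delta_1,\dots,\Delta_p$ be the disk components of $F\cap N$. Remove the annular components of $F\cap N$ from $F$. Each remaining piece contains a curve isotopic to $\gamma$: take a curve parallel to its boundary, or $\gamma$ itself if no annulus was removed. In each piece, take as many disjoint parallel copies of this curve as there are disks $\Delta_j$ in the piece. Choose a small disk centered on each copy, and move these disks onto the $\Delta_j$ by an isotopy supported in the piece. This produces disjoint arcs $b_j$, properly embedded in $F\setminus\Int N$, such that a neighborhood of $\Delta_j\cup b_j$ in $F$ is a $\gamma$-annulus. Let $R$ be the union of $N$ and thin 4-dimensional 1-handles with cores $b_j$. Then $F\cap R$ is a disjoint union of $\gamma$-annuli.

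Since $N$ and $\partial N$ are simply connected, the inclusion $X_m\setminus\Int N\to X_m$ induces an isomorphism on $\pi_1$. Since $\gamma$ is null-homotopic, each $b_j$ is therefore homotopic in $X_m\setminus\Int N$, relative to its endpoints, into $\partial N$. Homotopic systems of disjoint arcs in a 4-manifold are isotopic, so the $b_j$ are simultaneously boundary parallel. Hence the 1-handles of $R$ are cancelled by disjoint 2-handles embedded in $X_m\setminus\Int R$.

Perturb the cores of these 2-handles so that their boundaries miss the link $F\cap\partial R$ and their interiors are transverse to $F$. Sufficiently thin 2-handles then meet $F$ in disks that are disjoint from $F\cap R$. Let $N'$ be the union of $R$, the 2-handles and a thin exterior collar. It is a block because the handles cancel, and it is adapted by construction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
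Put $h=\gsing(\beta)$ and take $F\subset X_m$ and $\gamma$ as in Lemma~\ref{lem:stable}. The manifold $Z$ is a regular neighborhood of $m$ transverse pairs of spheres joined by arcs. After an isotopy, $F$ is in general position with respect to this complex and meets at least one of the spheres. A thin regular neighborhood of the complex then meets $F$ in disks. So after a further isotopy of $F$, the block $Z$ is adapted. Applying Lemma~\ref{lem:blocks} twice gives
\[Z\subset R_0\subset N_1\subset R_1\subset N_2,\]
where $N_1$ and $N_2$ are blocks and $F\cap R_i$ consists of $c_i\geq1$ disjoint $\gamma$-annuli. Condition (a) of Proposition~\ref{prop:trade} holds, and so does (b), because $N_1$ is simply connected. None of these choices involves $n$.

Since $\beta\cdot\beta=0$, the surface $F$ has a tubular neighborhood $F\times D$, where $D\subset\C$ is the closed disk of radius $2$. Choose it so that $R_i\cap(F\times D)=(R_i\cap F)\times D$ for $i=0,1$. Since $\gamma$ is nonseparating, there is a smooth map $\phi\colon F\to S^1$ of degree one on $\gamma$. Define the cable
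\begin{equation}\label{eq:cable}
F_n=\{(x,z)\in F\times D : z^n=\phi(x)\}.
\end{equation}
It is a smoothly embedded connected $n$-fold cover of $F$. It has genus $nh+1$, represents $n\beta$, and is transverse to $\partial R_0$ and $\partial R_1$.

Let $A$ be a component of $F\cap R_i$. As $\phi$ has degree $\pm1$ on the core of $A$, the part of $F_n$ over $A$ is connected; it is the $(n,\pm1)$-cable pattern times an interval. Thus $F_n\cap R_i$ has $c_i$ components. The space $(A\times D)\setminus F_n$ is a bundle over $A$ with section $A\times\{0\}$, and its fiber is a disk with $n$ punctures. Base the meridians of the punctures at $0$ along radial segments. The monodromy is a rotation by $\pm2\pi/n$ and permutes these meridians cyclically. Hence $\pi_1((A\times D)\setminus F_n)$ is generated by two elements: one meridian and the core of $A\times\{0\}$.

The manifold $E_i=R_i\setminus(F\times\Int D)$ is compact, connected and independent of $n$. Say that $\pi_1(E_i)$ is generated by $\rho_i$ elements. The space $R_i\setminus F_n$ is obtained from $E_i$ by attaching the $c_i$ bundles above along the connected sets $A\times\partial D$. By van Kampen's theorem, $\pi_1(R_i\setminus F_n)$ is generated by $\rho_i+2c_i$ elements. Proposition~\ref{prop:trade}, applied to $\Sigma=F_n$, now gives
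\[\gtop(n\beta)\leq nh+1+2m+3c_0+3c_1+\rho_0+\rho_1.\qedhere\]
\end{proof}

\section{Exchanging $S^2\times S^2$ summands for genus}\label{sec:trade}

In this section we prove Proposition~\ref{prop:trade}, after recalling the background that it needs.

\subsection*{Intersection numbers and tubes}
A \emph{framed sphere} in a connected 4-manifold $Y$ is a based generically immersed 2-sphere with trivial normal bundle. With $G=\pi_1(Y)$, framed spheres have intersection numbers $\lambda(a,b)\in\Z[G]$ and self-intersection numbers $\mu(a)$. The latter lie in the quotient of $\Z[G]$ by the additive subgroup generated by all $g-g^{-1}$. These numbers depend only on the classes of the framed spheres in $\pi_2(Y)$, and for $u,v\in\Z[G]$ they satisfy
\[\lambda(ua,vb)=u\lambda(a,b)\bar v,\qquad \lambda(a,a)=\mu(a)+\overline{\mu(a)},\]
\[\mu(a+b)=\mu(a)+\mu(b)+\lambda(a,b),\qquad \mu(ua)=u\mu(a)\bar u;\]
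see~\cite[Theorem~5.2]{Wall}. We also use two standard facts about a smooth oriented surface $\Sigma$ in a 4-manifold.

\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} Adding a tube to $\Sigma$ along an arc, compatibly with orientations, preserves the homology class. The group of the complement changes by adding one relation, which identifies the meridians at the two ends of the arc~\cite{Boy}.
\item\label{T2} Taking the connected sum of $\Sigma$ with an unknotted torus in a small ball $U$ does not change the group of the complement. Afterwards $\pi_1(U\setminus\Sigma)$ is infinite cyclic, generated by a meridian $t$, and $U\setminus\Sigma$ contains framed spheres $x,y$ with $\mu(x)=\mu(y)=0$ and $\lambda(x,y)=1-t$.
\end{enumerate}
The second fact holds because the exterior of the unknotted torus in $S^4$ has equivariant intersection form $\left[\begin{smallmatrix}0&1-t\\1-t^{-1}&0\end{smallmatrix}\right]$~\cite{CoP}, and $\lambda$ determines $\mu$ over $\Z[t^{\pm1}]$.

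\subsection*{Sphere embedding after Freedman and Quinn}
We use the terminology of~\cite{DET}. A group $\Gamma$ is \emph{good} if, for every disk-like capped grope of height $1.5$ and every homomorphism from its fundamental group to $\Gamma$, the capped grope contains an immersed disk with the same framed boundary whose double point loops map to the identity. Cyclic groups are good~\cite[Chapter~19]{DET}. Spheres $g_i$ are \emph{geometrically dual} to surfaces $f_i$ if $g_i$ meets $f_i$ transversely in one point and misses $f_j$ for $j\neq i$.

The sphere embedding theorem~\cite{FQ,DET,PRT} is usually stated for a single manifold with good fundamental group. We need the following relative form, and we explain how the published proof gives it.

\begin{thm}\label{thm:sphere}
Let $Y$ be a connected smooth 4-manifold and let $Y'\subset Y$ be a connected open subset such that $\pi_1(Y')\to\pi_1(Y)$ has cyclic image. Let $f_1,g_1,\dots,f_m,g_m$ be framed spheres in $Y'$ which, over $\Z[\pi_1(Y')]$, satisfy
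\[\lambda(f_i,g_j)=\delta_{ij},\qquad\lambda(f_i,f_j)=\lambda(g_i,g_j)=0,\qquad\mu(f_i)=\mu(g_i)=0.\]
Then $Y$ contains $m$ disjoint locally flat embedded spheres with trivial normal bundles that have geometrically dual immersed spheres in $Y$.
\end{thm}

\begin{proof}
The proof of the disk embedding theorem in~\cite{DET} has three stages. (Spheres are treated as disks by deleting a small ball about a point of each $f_i$.)
\begin{enumerate}[label=(\Roman*)]
\item \cite[Chapter~16]{DET}. In any smooth 4-manifold, spheres with these intersection numbers can be moved by regular homotopies so that the following holds. The $g_i$ are geometrically dual to the $f_i$, and the double points of $\bigcup f_i$ are paired by framed Whitney circles. In the exterior of $\bigcup f_i$, these circles bound a properly immersed collection of capped gropes of height two with geometrically dual spheres.
\item \cite[Chapter~17]{DET}. In a smooth 4-manifold $M$ with good fundamental group, such a collection can be replaced by disjoint one-storey capped towers with the same attaching regions, at least four surface stages, and geometrically dual spheres.
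\item \cite[Chapter~18 and Part~IV]{DET}. Each such tower contains a locally flat embedded disk with the same framed boundary.
\end{enumerate}
Stages (I) and (III) make no assumption on any fundamental group, and stage (II) uses its assumption once. There one raises the height of the gropes inside a neighborhood of the given collection. One then applies the definition of a good group to the inclusion-induced homomorphisms from the groups of the top subgropes to $\pi_1(M)$. This yields caps whose double point loops are null-homotopic in $M$, and the null-homotopies become the tower caps. So stage (II) only requires that these homomorphisms have good image. The version for a good image is also the one used in~\cite[Section~3]{ChP}.

Carry out (I) in $Y'$, and let $M'\subset M$ be the exteriors of $\bigcup f_i$ in $Y'$ and $Y$. Because of the dual spheres $g_i$, the inclusion $M\to Y$ induces an isomorphism on $\pi_1$. Thus $\pi_1(M')\to\pi_1(M)$ has cyclic image. The gropes and their dual spheres lie in $M'$, so the homomorphisms in (II) have cyclic image, and we can carry out (II) and (III) in $M$. We obtain disjoint locally flat framed Whitney disks with geometrically dual spheres in $M$. Tube the $g_i$ into these spheres to make them disjoint from the Whitney disks. The Whitney moves now embed the $f_i$ disjointly and keep the $g_i$ geometrically dual to them.
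\end{proof}

It matters here that the intersection numbers are computed over $\Z[\pi_1(Y')]$, and not merely over the cyclic image. This is what keeps stage (I) inside $Y'$.

\subsection*{Proof of Proposition~\ref{prop:trade}}
We modify $\Sigma$ several times without changing its name. As $\Sigma$ is connected, each tube raises its genus by one. Choose a base point in $\Int Z\setminus\Sigma$.

\begin{proof}[Proof of Proposition~\ref{prop:trade}]
\textbf{Step 1}: making the meridian central in $R_0$.

Add $c_0-1$ tubes in $\Int R_0$ so that $\Sigma\cap R_0$ becomes connected. By~\ref{T1}, the group $\pi_1(R_0\setminus\Sigma)$ is still generated by $r_0$ elements. Fix a based meridian $t$. For each generator $w$, add a tube in $\Int R_0$ along an arc that follows $w$ and has both ends next to this meridian. This imposes the relation $wtw^{-1}=t$.

Write $Y_0=\Int R_0\setminus\Sigma$, $G=\pi_1(Y_0)$ and $\pi=\pi_1(R_0)$. Now $t$ is central in $G$. The kernel of the surjection $G\to\pi$ is normally generated by $t$, so it is the cyclic group $\langle t\rangle$, and
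\begin{equation}\label{eq:kernel}
\ker(\Z[G]\to\Z[\pi])=\Z[G](1-t).
\end{equation}
Moreover $\pi_1(\Sigma\cap R_0)\to\pi$ is onto, since $\Sigma$ now contains a loop following each generator.

\medskip
\textbf{Step 2}: moving the spheres of $Z$ off the surface.

Let $s_1,\dots,s_{2m}\in\pi_2(R_0)$ be the classes of the standard embedded spheres in $Z$, based inside $Z$. They have $\mu(s_i)=0$ and $\lambda(s_i,s_j)=H_{ij}$, where $H$ is the block sum of $m$ copies of $\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]$. We claim that each $s_i$ is the image of some $e_i\in\pi_2(Y_0)$.

Let $\widetilde R$ be the universal cover of $\Int R_0$, and let $\widetilde\Sigma$ and $\widetilde Y$ be the preimages of $\Sigma$ and $Y_0$. By Step 1, the surface $\widetilde\Sigma$ is connected and $\pi_1(\widetilde Y)=\langle t\rangle$. In the exact sequence
\[H_2(\widetilde Y)\longrightarrow H_2(\widetilde R)=\pi_2(R_0)\longrightarrow H_2(\widetilde R,\widetilde Y)\cong H_0(\widetilde\Sigma)=\Z,\]
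the class $s_i$ maps to its algebraic intersection number with $\Sigma$. This is zero, because $[\Sigma]$ lies in $H_2(X)$. So $s_i$ comes from $H_2(\widetilde Y)$. Cyclic groups have trivial second homology, so $\pi_2(Y_0)=\pi_2(\widetilde Y)\to H_2(\widetilde Y)$ is onto by Hopf's theorem. This proves the claim.

The homological self-intersection of $e_i$ is zero. A generic immersion representing $e_i$ therefore has even normal Euler number, and after adding cusps it is a framed sphere. Over $\Z[\pi]$, the intersection numbers of the $e_i$ agree with those of the $s_i$. By~\eqref{eq:kernel}, there are elements $u_{ij}\in\Z[G]$, for $1\leq i\leq j\leq 2m$, such that in $Y_0$
\begin{equation}\label{eq:defect}
\lambda(e_i,e_j)=H_{ij}+u_{ij}(1-t)\quad\text{for }i<j,\qquad\mu(e_i)=u_{ii}(1-t).
\end{equation}

\medskip
\textbf{Step 3}: correcting the intersection numbers.

Take the connected sum of $\Sigma$ with $2m$ unknotted tori, in disjoint small balls in $\Int R_0$ that miss the $e_i$. This changes neither $G$ nor~\eqref{eq:defect}. By~\ref{T2} and the centrality of $t$, the new $Y_0$ contains framed spheres $x_i,y_i$, for $1\leq i\leq2m$, with
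\[\lambda(x_i,y_j)=\delta_{ij}(1-t),\qquad\lambda(x_i,x_j)=\lambda(y_i,y_j)=0,\qquad\mu(x_i)=\mu(y_i)=0.\]
They are disjoint from all the $e_j$. Define framed spheres
\[e_i'=e_i+y_i-\sum_{k\geq i}u_{ik}x_k.\]
For $i<j$, the sphere $x_i$ does not occur in $e_j'$. Hence
\[\lambda(e_i',e_j')=\lambda(e_i,e_j)-u_{ij}\lambda(x_j,y_j)=H_{ij}\qquad\text{and}\qquad\mu(e_i')=\mu(e_i)-u_{ii}\lambda(x_i,y_i)=0.\]
So $f_i=e'_{2i-1}$ and $g_i=e'_{2i}$ satisfy the equations of Theorem~\ref{thm:sphere} over $\Z[G]$.

\medskip
\textbf{Step 4}: making the meridian central in $R_1$.

By~\ref{T1} and~\ref{T2}, the surface $\Sigma\cap R_1$ still has at most $c_1$ components, and $\pi_1(R_1\setminus\Sigma)$ is still generated by $r_1$ elements. Repeat Step 1 in $R_1$, using at most $c_1-1+r_1$ tubes, and let $Y=\Int R_1\setminus\Sigma$ for the resulting surface. The kernel of $\pi_1(Y)\to\pi_1(R_1)$ is cyclic.

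By general position, we may choose the arcs guiding these tubes to miss the spheres $f_i,g_i$ and to be transverse to $\partial R_0$. Let $Y'$ be obtained from the manifold $Y_0$ of Step 3 by removing thin closed neighborhoods of the arcs, inside which the tubes are added. Then $Y'$ is an open subset of $Y$ containing the $f_i$ and $g_i$. Arcs have codimension three, so $Y'$ is connected and $\pi_1(Y')\to G$ is an isomorphism. The equations of Step 3 therefore hold over $\Z[\pi_1(Y')]$.

Every loop in $Y'$ lies in $R_0$, and is thus null-homotopic in $R_1$ by (b). It follows that $\pi_1(Y')\to\pi_1(Y)$ has cyclic image. Theorem~\ref{thm:sphere} gives $m$ disjoint locally flat spheres in $Y$ with trivial normal bundles and geometrically dual spheres.

\medskip
\textbf{Step 5}: surgery.

By (a), the spheres and their duals lie in a block $N=(B\setminus\Int B_0)\cup Z$. Let $N^*$ be the result of surgery on the $m$ embedded spheres, using neighborhoods disjoint from $\Sigma$. Since $N$ is simply connected and the spheres have geometric duals, $N^*$ is simply connected. Its boundary is $S^3$, and $\chi(N^*)=\chi(N)-2m=1$. So $N^*$ is contractible, and hence homeomorphic to a 4-ball by Freedman's theorem~\cite{Fre}. By coning, the identification $\partial N^*=\partial B$ extends to a homeomorphism $N^*\to B$.

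The surface $\Sigma$ survives the surgery and becomes a connected locally flat surface in
\[(X\setminus\Int B)\cup N^*\cong X.\]
Its part outside $B$ has never been changed, and $H_2(X)\to H_2(X,B)$ is an isomorphism, so it represents $\beta$. In total we raised the genus by at most $(c_0-1+r_0)+2m+(c_1-1+r_1)$.
\end{proof}

\section{Contrast with the smooth setting}\label{sec:smooth}

Together, Theorem~\ref{thm:main} and~\eqref{eq:smooth} give a linear gap between the two genera whenever $|K\cdot\alpha|>\frac12\|\alpha\|_1$. This happens even in aspherical manifolds, as we now verify for Example~\ref{ex:product}.

\begin{prop}
Let $S$ be a closed surface of genus two, let $\iota$ be an orientation preserving smooth involution of $S$ with two fixed points, and let $\Delta,\Gamma\subset S\times S$ be the diagonal and the graph of $\iota$. Then $\alpha=[\Delta]+[\Gamma]$ has square zero, and
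\[\gsm(n\alpha)=4n+1\quad\text{for all }n\geq1,\qquad\text{whereas}\qquad\lim_{n\to\infty}\frac{\gtop(n\alpha)}{n}=2.\]
\end{prop}

\begin{proof}
Choose a complex structure on $S$ for which $\iota$ is holomorphic. The complex curves $\Delta$ and $\Gamma$ each have self-intersection $\chi(S)=-2$, and they meet transversely in two points. Thus $\alpha\cdot\alpha=-2-2+4=0$.

The fundamental class of $S$ has Gromov norm $4$~\cite{Gro}, so $\|\alpha\|_1\leq8$. Projection to a factor sends $\alpha$ to $2[S]$ and does not increase the norm, so $\|\alpha\|_1=8$. Theorem~\ref{thm:main} gives the topological statement.

Both projections have degree two on $\alpha$, and the canonical class of $S$ has degree two. Hence the canonical class of $S\times S$ satisfies $K\cdot\alpha=8$. No sphere represents $n\alpha$, because $S\times S$ is aspherical. The adjunction inequality~\cite{KM,Tau} therefore gives $2\gsm(n\alpha)-2\geq8n$. Conversely, resolving the two points of $\Delta\cap\Gamma$ gives a connected smooth surface of genus five with trivial normal bundle. Its cable, defined as in~\eqref{eq:cable}, represents $n\alpha$ and has genus $4n+1$.
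\end{proof}

\begin{thebibliography}{BKKPR21}

\bibitem[BG88]{BG} J.~Barge and \'E.~Ghys, \emph{Surfaces et cohomologie born\'ee}, Invent. Math. 92 (1988).

\bibitem[BKKPR21]{DET} S.~Behrens, B.~Kalm\'ar, M.~H.~Kim, M.~Powell and A.~Ray (eds.), \emph{The disc embedding theorem}, Oxford University Press, 2021.

\bibitem[Boy88]{Boy} J.~Boyle, \emph{Classifying 1-handles attached to knotted surfaces}, Trans. Amer. Math. Soc. 306 (1988).

\bibitem[Cha08]{Cha} J.~C.~Cha, \emph{Topological minimal genus and $L^2$-signatures}, Algebr. Geom. Topol. 8 (2008).

\bibitem[ChP16]{ChP} J.~C.~Cha and M.~Powell, \emph{Casson towers and slice links}, Invent. Math. 205 (2016).

\bibitem[CoP23]{CoP} A.~Conway and M.~Powell, \emph{Embedded surfaces with infinite cyclic knot group}, Geom. Topol. 27 (2023).

\bibitem[CL15]{CL} D.~Crowley and C.~L\"oh, \emph{Functorial seminorms on singular homology and (in)flexible manifolds}, Algebr. Geom. Topol. 15 (2015).

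\bibitem[DL23]{DL} J.~G.~Dorfmeister and T.-J.~Li, \emph{The minimal genus problem}, arXiv:2303.03257.

\bibitem[FL19]{FL} P.~Feller and L.~Lewark, \emph{Balanced algebraic unknotting, linking forms, and surfaces in three- and four-space}, arXiv:1905.08305.

\bibitem[FMP19]{FMP} P.~Feller, A.~N.~Miller and J.~Pinz\'on-Caicedo, \emph{A note on the topological slice genus of satellite knots}, arXiv:1908.03760; published in Algebr. Geom. Topol. 22 (2022).

\bibitem[Fre82]{Fre} M.~H.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).

\bibitem[FK78]{FK} M.~H.~Freedman and R.~Kirby, \emph{A geometric proof of Rochlin's theorem}, Proc. Sympos. Pure Math. 32, Part 2, Amer. Math. Soc., 1978.

\bibitem[FQ90]{FQ} M.~H.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[Gab83]{Gab} D.~Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).

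\bibitem[Gro82]{Gro} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem[HL19]{HL} N.~Heuer and C.~L\"oh, \emph{The spectrum of simplicial volume}, arXiv:1904.04539; published in Invent. Math. 223 (2021).

\bibitem[KPRT24]{KPRT} D.~Kasprowski, M.~Powell, A.~Ray and P.~Teichner, \emph{Embedding surfaces in 4-manifolds}, Geom. Topol. 28 (2024).

\bibitem[KP20]{KP} T.~Kastenholz and M.~Pedron, \emph{The minimal genus of homology classes in a finite 2-complex}, arXiv:2002.08485.

\bibitem[KM94]{KM} P.~B.~Kronheimer and T.~S.~Mrowka, \emph{The genus of embedded surfaces in the projective plane}, Math. Res. Lett. 1 (1994).

\bibitem[LW97]{LW} R.~Lee and D.~M.~Wilczy\'nski, \emph{Representing homology classes by locally flat surfaces of minimum genus}, Amer. J. Math. 119 (1997).

\bibitem[McC19]{McC} D.~McCoy, \emph{Null-homologous twisting and the algebraic genus}, arXiv:1908.04043.

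\bibitem[PRT20]{PRT} M.~Powell, A.~Ray and P.~Teichner, \emph{The 4-dimensional disc embedding theorem and dual spheres}, arXiv:2006.05209.

\bibitem[Rok71]{Rok} V.~A.~Rokhlin, \emph{Two-dimensional submanifolds of four-dimensional manifolds}, Funct. Anal. Appl. 5 (1971).

\bibitem[Tau94]{Tau} C.~H.~Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994).

\bibitem[Thu86]{Thu} W.~P.~Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. 59 (1986), no.~339.

\bibitem[Wal99]{Wall} C.~T.~C.~Wall, \emph{Surgery on compact manifolds}, 2nd ed., Amer. Math. Soc., 1999.

\end{thebibliography}
\end{document}
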